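\documentclass[10pt]{article}

\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\mC}{\mathbb{C}}
\newcommand{\mP}{\mathbb{P}}
\newcommand{\bq}{\bar q}
\newcommand{\ddb}{i\partial\bar\partial}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\im}{im}

\title{Polynomial Castelnuovo-de Franchis inequalities for\\ quasi-projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $U$ be a smooth complex quasi-projective variety of dimension $d\geq 3$ without higher irrational pencils, and let $\bq$ be its logarithmic irregularity. We prove that for $2\leq p\leq d$ the products of $p$ logarithmic 1-forms span a space whose dimension is at least a constant times a power of $\bq$ with exponent bigger than one. For $p=2$ the exponent is $\frac32-\frac1{2(d-1)}$. It follows that on every smooth quasi-projective variety, all the logarithmic 1-forms except at most $34\,b_2(\pi_1)^{4/5}+2$ come from a single variety of dimension at most two.
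\end{abstract}

\section{Introduction}

A variety with many 1-forms and few 2-forms tends to be fibred. The oldest statement of this kind is the Castelnuovo-de Franchis inequality: a projective surface without fibrations onto curves of genus at least two has $p_g\geq 2q-3$. Such inequalities detect fibrations from numerical invariants. They also restrict fundamental groups, because the product of two 1-forms is a cup product of classes of degree one.

For a projective variety of dimension $d$ without higher irrational pencils, the theorem of Catanese \cite{Cat} and Ran \cite{Ran} gives $h^{p,0}>p(q-p)$. Further inequalities were found by Causin and Pirola \cite{CP}, Pareschi and Popa \cite{PP}, Lazarsfeld and Popa \cite{LP} and Lombardi \cite{Lom}. Our starting point is the work of Gonz\'alez-Alonso \cite{GA1} (see also \cite{GA2}), who proved that for $q\geq 2d$
\begin{equation}\label{GA}
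h^{2,0}\geq 2(d-1)q-\binom{2d-1}{2}.
\end{equation}
For surfaces, Du and Ling \cite{DL} have recently excluded the equality $p_g=2q-3$ when $q\geq 6$. For fixed $d$, these lower bounds on $h^{2,0}$ grow linearly with $q$.

The same question can be asked for any smooth quasi-projective variety $U$, with logarithmic forms in place of holomorphic ones. This setting includes complements of hypersurfaces and subvarieties of algebraic tori. The Castelnuovo-de Franchis theorem was extended to it by Bauer \cite{Bau} and Arapura \cite{Ara}, and it leads again to linear inequalities; see Pardini and Tirabassi \cite{PT} for recent results on open surfaces. Forms with non-zero residues are not square integrable, so the Hodge-Riemann relations do not apply to them directly.

We show that from dimension three on the growth is faster than linear by a fixed power, with no assumption on the boundary or on the residues. Write $\bar h^{p,0}(U)$ for the dimension of the space of logarithmic $p$-forms, $\bq=\bar h^{1,0}(U)$, and $r_p(U)$ for the dimension of the subspace spanned by products of logarithmic 1-forms. Thus $r_p(U)\leq \bar h^{p,0}(U)\leq b_p(U)$.

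\begin{thm}\label{A}
Let $U$ be a smooth quasi-projective variety of dimension $d\geq 3$, with $\bq\geq d$ and without higher irrational pencils (Definition \ref{pencil}). Then for $2\leq p\leq d$
$$\bar h^{p,0}(U)\ \geq\ r_p(U)\ \geq\ \frac{1}{(3d)^p}\,(\bq-d+1)^{1+\frac{(p-1)(d-2)}{2(d-1)}}.$$
\end{thm}

For $p=2$ the exponent is $5/4$ for threefolds and $4/3$ for fourfolds, and it tends to $3/2$. The proof allows pencils, as long as none of them accounts for nearly all the forms. This gives a statement with no hypotheses, in which the size of the fibration is controlled by the fundamental group.

\begin{thm}\label{B}
Every smooth quasi-projective variety $U$ admits a morphism to a semi-abelian variety $G$ whose image generates $G$ and has dimension at most two, with
$$\dim G\ \geq\ \bq-2-34\, b_2\left(\pi_1(U)\right)^{4/5}.$$
\end{thm}

Hence $b_2(\pi_1(U))$ can be $o(\bq^{\,5/4})$ only if almost all the 1-forms come from one curve or one surface. We do not know whether the exponents are optimal, and for surfaces our argument gives nothing beyond a linear bound.

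The proof has three steps. First, convex functions of the primitives of the logarithmic forms define positive currents of finite mass, which satisfy a Khovanskii-Teissier inequality \cite{DDL1,DDL2}. Next, we choose a metric on the space of 1-forms by minimizing a volume. In this metric the tangent spaces of $U$ are spread out, and we obtain estimates in degree one and in top degree. Finally, the strong subadditivity of entropy \cite{LR} interpolates between these two degrees. The last step is the one which gives a superlinear bound for 2-forms.

The choice of the metric follows the scaling method of Gurvits \cite{Gur} and the extremal positions of convex bodies of Giannopoulos and Milman \cite{GM}. Anari, Oveis Gharan and Vinzant \cite{AOV} combined Hodge index inequalities with entropy to count bases of matroids, and their argument is a discrete relative of ours.

\section{Notations and preliminaries}

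All varieties are complex and irreducible. We fix a smooth quasi-projective variety $U$ of dimension $d$ and a smooth projective compactification $X$ whose boundary $D=\sum D_j$ has simple normal crossings. The spaces $H^0(X,\Omega^p_X(\log D))$ depend only on $U$ and are preserved by pull-back. Their elements are closed, and they inject into $H^p(U,\mC)$ \cite{Del}. We set $V=H^0(X,\Omega_X^1(\log D))$, so that $r_p(U)$ is the rank of the wedge product
$$\psi_p:\bigwedge^p V\longrightarrow H^0\left(X,\Omega_X^p(\log D)\right).$$
The {\em rank} $\rk W$ of a subspace $W\subseteq V$ is the dimension of its image in the cotangent space at a general point.

Let $a:U\to G$ be a morphism to a semi-abelian variety. The differences of points of $a(U)$ generate a connected algebraic subgroup, which is dominated by a power of $U$ through a sum of differences. By generic smoothness, an invariant 1-form vanishes on this subgroup if and only if its pull-back to $U$ is zero. We call $a$ {\em generating} if the subgroup is $G$. In this case the invariant 1-forms of $G$ are identified with a subspace $V_a\subseteq V$. The quasi-Albanese morphism is generating and has $V_a=V$ \cite{Iit}.

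\begin{df}[Excess, higher irrational pencil]\label{pencil}
The {\em dimension} of a generating morphism $a:U\to G$ is $\dim \overline{a(U)}=\rk V_a$, and its {\em excess} is $e(a)=\dim G-\dim\overline{a(U)}$. We call $a$ a {\em higher irrational pencil} if its dimension is less than $d$ and $e(a)>0$. We denote by $e_n(U)\geq 0$ the largest excess of a generating morphism of dimension less than $n$.
\end{df}

For projective $U$, the Stein factorization of such a pencil is a fibration onto a variety of Albanese general type, as in \cite{Cat}. We need the following logarithmic version of the theorem of Catanese and Ran. The argument is the usual one.

\begin{lem}\label{CdF}
Let $a:U\to G$ be generating and let $W\subseteq V_a$. There is a semi-abelian quotient $\pi:G\to G'$ such that $\pi\circ a$ has dimension at most $\rk W$ and excess at least $\dim W-\rk W$.
\end{lem}
\begin{proof}
Let $r=\rk W$, and take a basis $w_1,\ldots,w_m$ of $W$ such that $w_1\wedge\cdots\wedge w_r\neq0$ on $U$. For $j>r$ write $w_j=\sum_{k\leq r}h_{jk}w_k$ with $h_{jk}\in\mC(U)$. As the forms are closed, $\sum_k dh_{jk}\wedge w_k=0$, and so $dh_{jk}\wedge w_1\wedge\cdots\wedge w_r=0$. Hence the $h_{jk}$ generate a field of transcendence degree at most $r$. Its algebraic closure in $\mC(U)$ defines a morphism $U^\circ\to Y$ on a dense open subset of $U$, with $\dim Y\leq r$. After shrinking, this morphism is smooth and topologically locally trivial, its fibres $F_y$ are connected, and the $h_{jk}$ are regular on $Y$.

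Let $N\subseteq V_a$ be the space of forms which restrict to zero on $F_y$. It is the kernel of $V_a\to H^1(F_y,\mC)$, so it does not depend on $y$. In particular $\rk N\leq\dim Y\leq r$. The $m-r$ independent forms $w_j-\sum_k h_{jk}(y)w_k$ vanish at every point of $F_y$ as cotangent vectors of $U$. They therefore belong to $N$, and $\dim N-\rk N\geq m-r$. If $G'$ is the quotient of $G$ by the subgroup generated by $a(F_y)-a(F_y)$, then $V_{\pi\circ a}=N$.
\end{proof}

Let $\sigma_j$ be the canonical section of ${\cal O}_X(D_j)$, and choose Hermitian metrics with $|\sigma_j|\leq 1$. We denote by ${\cal T}$ the space of real pluriharmonic functions on $U$ of the form
\begin{equation}\label{ell}
\ell=\sum c_j\log|\sigma_j|^2+\varphi,\qquad c_j\in\mathbb R,\quad \varphi\in C^\infty(X),
\end{equation}
modulo constants. The form $\partial\ell$ belongs to $V$ and has residues $c_j$, and these determine $\ell$. By the $\partial\bar\partial$-lemma, every real relation $\sum c_j\,c_1(D_j)=0$ arises from some $\ell$. The residues of any element of $V$ satisfy such a relation with complex coefficients. Therefore
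$$V=H^0(X,\Omega_X^1)\oplus\partial({\cal T}\otimes\mC).$$

\begin{df}[Split subspace]
A subspace $E\subseteq V$ is {\em split} if $E=E_0\oplus\partial(T\otimes\mC)$ for a complex subspace $E_0\subseteq H^0(X,\Omega_X^1)$ and a real subspace $T\subseteq{\cal T}$.
\end{df}

We will use two known results. The first concerns the non-pluripolar product $\langle S_1\wedge\cdots\wedge S_n\rangle$ of closed positive $(1,1)$-currents on a compact K\"ahler manifold of dimension $n$ \cite{BEGZ}. This is a finite positive measure with no mass on proper analytic subsets. On an open set where the currents have continuous potentials it is the Bedford-Taylor product.

\begin{thm}[Darvas, Di Nezza and Lu \cite{DDL1,DDL2}; see also Witt Nystr\"om \cite{WN}]\label{DDL}
Let $S_k=\beta_k+\ddb\varphi_k$ and $S'_k=\beta_k+\ddb\varphi'_k$, for $1\leq k\leq n$, be closed positive $(1,1)$-currents on a compact K\"ahler manifold of dimension $n$, with $\beta_k$ smooth and $\varphi_k,\varphi_k'$ quasi-plurisubharmonic.
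\begin{enumerate}
\item If $\varphi_k\leq\varphi'_k+O(1)$ for all $k$, then $\int\langle S_1\wedge\cdots\wedge S_n\rangle\leq\int\langle S'_1\wedge\cdots\wedge S'_n\rangle$.
\item $\int\langle S_1\wedge\cdots\wedge S_n\rangle\geq\prod_k\left(\int\langle S_k^n\rangle\right)^{1/n}$.
\end{enumerate}
\end{thm}

A {\em state} on a finite-dimensional Hermitian space is a positive semidefinite operator $\rho$ of trace one. Its {\em entropy} $S(\rho)=-\tr(\rho\log\rho)$ satisfies, by Jensen's inequality,
\begin{equation}\label{jensen}
\log\rk\rho\ \geq\ S(\rho)\ \geq\ -\log\tr\rho^2\ \geq\ -\log\|\rho\|,
\end{equation}
where $\|\rho\|$ is the largest eigenvalue.

\begin{thm}[Strong subadditivity, Lieb and Ruskai \cite{LR}]\label{SSA}
Let $\rho_{ABC}$ be a state on $A\otimes B\otimes C$, and let $\rho_{AB},\rho_{BC},\rho_B$ be obtained from it by taking the trace over the omitted factors. Then
$$S(\rho_{ABC})+S(\rho_B)\leq S(\rho_{AB})+S(\rho_{BC}).$$
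\end{thm}

\section{The extremal metric}\label{metric}

In this section we fix integers $2\leq n\leq d$ and $\delta\geq1$, and a split subspace $E=E_0\oplus\partial(T\otimes\mC)$ of dimension $s$ such that
\begin{equation}\label{hyp}
\text{every subspace $W\subseteq E$ of codimension less than $\delta$ has } \rk W\geq n.
\end{equation}
We first reduce to dimension $n$.

\begin{lem}
There is a smooth locally closed subvariety $Z\subseteq U$ of dimension $n$ on which every $W\subseteq E$ of codimension less than $\delta$ has rank $n$.
\end{lem}
\begin{proof}
Given $x\in U$ and an $n$-plane $\Pi\subseteq T_xU$, the subspaces $W$ of codimension $\delta-1$ which surject onto $\Pi^*$ form a Zariski open subset of a Grassmannian. By (\ref{hyp}), each $W$ lies in one of these open subsets, and $x$ can be any general point. By noetherianity, finitely many pairs $(x_k,\Pi_k)$ with distinct $x_k$ suffice to cover the Grassmannian. By Bertini's theorem, $d-n$ general hypersurfaces of large degree which pass through the $x_k$ and are tangent to the $\Pi_k$ cut out an irreducible subvariety, smooth at $x_k$ with tangent space $\Pi_k$. We take $Z$ to be its smooth locus.
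\end{proof}

We fix such a $Z$ and a point $x_0\in Z$, and represent the elements of $T$ by functions vanishing at $x_0$. Evaluation gives a pluriharmonic map
$$L:Z\longrightarrow T^*,\qquad L(x_0)=0.$$
We also regard each $\ell\in T$ as a linear function $\ell(u)$ of $u\in T^*$.

\begin{df}[Admissible current]
A current on $Z$ is {\em admissible} if it has the form
$$\omega(\theta,g)=\theta+\ddb(g\circ L),$$
where $\theta$ is a finite sum of forms $i\alpha\wedge\bar\alpha$ with $\alpha\in E_0$, and $g$ is a convex Lipschitz function on $T^*$.
\end{df}

The function $g\circ L$ is continuous and plurisubharmonic. Hence admissible currents are closed and positive, and they have Bedford-Taylor products. We write $(\omega_1\cdots\omega_n)=\int_Z\omega_1\wedge\cdots\wedge\omega_n$. This expression is symmetric, and it is additive and positively homogeneous in each argument.

\begin{lem}\label{int}
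The numbers $(\omega_1\cdots\omega_n)$ are finite, and they have the following properties.
\begin{enumerate}
\item They do not decrease if $\omega(\theta,g)$ is replaced by $\omega(\theta',g')$ with $\theta\leq\theta'$ and $g\leq g'+O(1)$. In particular, they depend on $g$ only up to a bounded function.
\item $(\omega^{n-1}\omega')^n\geq(\omega^n)^{n-1}(\omega'^{\,n})$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\overline Z$ be a smooth projective compactification of $Z$ with a morphism to $X$. Put $|\sigma|=\prod|\sigma_j|$, and let $\Theta$ be the smooth form on $\overline Z$ which equals $-\ddb\log|\sigma|^2$ on $Z$. By (\ref{ell}), for large $C$ the function $\varphi=g\circ L+C\log|\sigma|^2$ is bounded above on $Z$. Since $C\Theta+\ddb\varphi\geq0$ on $Z$, it extends to a quasi-plurisubharmonic function on $\overline Z$ satisfying the same inequality. Thus $\theta+C\Theta+\ddb\varphi$ is a closed positive extension of $\omega(\theta,g)$, and $(\omega_1\cdots\omega_n)$ is the mass of the non-pluripolar product of these extensions. Monotonicity in $\theta$ is clear from positivity. The other claims follow from Theorem \ref{DDL}, using the same $C$ for $g$ and $g'$.
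\end{proof}

The forms we really want to integrate are $i\partial\ell\wedge\bar\partial\ell=\ddb(\ell^2/2)$. They are not admissible, because a quadratic function is not Lipschitz. We therefore extend quadratic functions from a ball by their tangent planes.

\begin{lem}\label{ext}
Let $u_k$ be orthonormal coordinates for a Euclidean norm $|\cdot|$ on $T^*$, let $\lambda_k\geq0$ and let $R>0$. The function
$$g_{\lambda,R}(u)=\frac1R\max_{|v|\leq R}\sum_k\lambda_k\left(u_kv_k-\frac{v_k^2}2\right)$$
is convex and Lipschitz, equals $\frac1{2R}\sum\lambda_ku_k^2$ for $|u|\leq R$, and differs from $\left(\sum\lambda_k^2u_k^2\right)^{1/2}$ by a bounded function.
\end{lem}
\begin{proof}
It is a maximum of affine functions with bounded slopes. If $|u|\leq R$, the maximum is attained at $v=u$. Dropping the bounded terms $v_k^2/2$ gives the last claim.
\end{proof}

By a {\em metric} $H$ we mean a Hermitian inner product on $E_0$ together with a Euclidean inner product on $T$. If $\alpha_j$ and $\ell_k$ are orthonormal bases, we set
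$$\theta_H=\sum_j i\alpha_j\wedge\bar\alpha_j,\qquad |u|_H=\Big(\sum_k\ell_k(u)^2\Big)^{1/2},\qquad \omega_H=\omega(\theta_H,|\cdot|_H),\qquad \vol(H)=(\omega_H^n).$$
By monotonicity and homogeneity, $\vol(H)$ is continuous in $H$.

Fix a reference metric $H_0$. Every metric $H$ has orthonormal bases of the form $\sqrt{\lambda_j}\,\alpha_j$ and $\lambda_k\ell_k$, where the $\alpha_j$ and the $\ell_k$ are orthonormal for $H_0$. We call these $s$ positive numbers $\lambda$ the {\em weights} of $H$, and denote their product by $\det H$. Let ${\cal H}$ be the set of metrics whose weights are all at most one. Equivalently, their norms on $E_0$ and $T$ are at least those of $H_0$.

\begin{lem}\label{coercive}
There is $c>0$ such that $\vol(H)\geq c\,(\det H)^{n/\delta}$ for all $H\in{\cal H}$.
\end{lem}
\begin{proof}
With bases as above, list the forms $\alpha_j$ and $\partial\ell_k$ as $e_1,\ldots,e_s$, in such a way that their weights satisfy $\lambda_1\geq\cdots\geq\lambda_s$. Fix a relatively compact neighbourhood $B$ of $x_0$ in $Z$ on which $|L|_{H_0}<1$, and put $m=s-\delta+1$. By Lemma \ref{int}, we may compute $\vol(H)$ after replacing $|\cdot|_H$ by the function of Lemma \ref{ext} for the norm $|\cdot|_{H_0}$ and $R=1$. This gives
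$$\vol(H)\geq\int_B\Big(\sum_{j\leq s}\lambda_j\,ie_j\wedge\bar e_j\Big)^n\geq\lambda_m^n\int_B\Big(\sum_{j\leq m}ie_j\wedge\bar e_j\Big)^n.$$
The last integral is positive, since $e_1,\ldots,e_m$ span a subspace of codimension $\delta-1$. It is bounded below independently of $H$, since the $H_0$-orthonormal bases form a compact set and each has finitely many orderings. Finally, $\lambda_m^\delta\geq\lambda_m\cdots\lambda_s\geq\det H$.
\end{proof}

Fix a real number $0<\tau<\delta$. By Lemma \ref{coercive}, the function
$$H\longmapsto\vol(H)\,(\det H)^{-n/\tau}$$
tends to infinity on ${\cal H}$ as $\det H\to0$. The subsets of ${\cal H}$ on which $\det H\geq\varepsilon>0$ are compact, so this function has a minimum. {\em From now on $H$ is a metric where the minimum is attained}, and all norms refer to $H$. For an admissible current $\omega'$ and a convex Lipschitz function $g$ we define
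$$\Lambda(\omega')=\frac{(\omega_H^{n-1}\omega')}{\vol(H)},\qquad \Lambda(g)=\Lambda(\omega(0,g)).$$
The functional $\Lambda$ is non-negative, additive, positively homogeneous and monotone, and $\Lambda(\omega_H)=1$. By Lemma \ref{int},
\begin{equation}\label{KT}
(\omega'^{\,n})\leq\Lambda(\omega')^n\vol(H).
\end{equation}
The next proposition says that each single form contributes little to $\omega_H$.

\begin{prop}\label{small}
Let $\alpha\in E_0$ and $\ell\in T$ be unit vectors, and put $N_\kappa(u)=\left(|u|^2+\kappa\,\ell(u)^2\right)^{1/2}$ for $|\kappa|<1$. Then
\begin{enumerate}
\item $\Lambda(i\alpha\wedge\bar\alpha)\leq\min\{1,1/\tau\}$;
\item $\Lambda(N_\kappa)-\Lambda(N_0)\leq\Lambda(N_0)-\Lambda(N_{-\kappa})\leq1-(1-\kappa)^{1/(2\tau)}$ for $0<\kappa<1$;
\item $\Lambda(|\ell(\cdot)|)\leq1/\sqrt\tau$.
\end{enumerate}
\end{prop}
\begin{proof}
For every $H'\in{\cal H}$, inequality (\ref{KT}) and the choice of $H$ give
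\begin{equation}\label{compare}
\Lambda(\omega_{H'})\geq\left(\frac{\vol(H')}{\vol(H)}\right)^{1/n}\geq\left(\frac{\det H'}{\det H}\right)^{1/\tau}.
\end{equation}
Complete $\alpha$ to an orthonormal basis, and define $H'$ by replacing $\alpha$ with $\sqrt{1-\kappa}\,\alpha$ in this basis. Norms do not decrease, so $H'\in{\cal H}$, and $\det H'=(1-\kappa)\det H$. Then (\ref{compare}) reads $1-\kappa\Lambda(i\alpha\wedge\bar\alpha)\geq(1-\kappa)^{1/\tau}$. Letting $\kappa\to0$ gives the bound $1/\tau$ in (1), and the bound $1$ follows from $i\alpha\wedge\bar\alpha\leq\theta_H$.

If instead we replace $\ell$ with $\sqrt{1-\kappa}\,\ell$, then $|\cdot|_{H'}=N_{-\kappa}$ and $\det H'=\sqrt{1-\kappa}\,\det H$. Now (\ref{compare}) is the second inequality in (2). The first one holds because $N_\kappa+N_{-\kappa}\leq2N_0$.

For (3), note that $xN_{-\kappa}+y\sqrt\kappa\,|\ell(\cdot)|\leq N_0$ whenever $x,y\geq0$ and $x^2+y^2=1$. Applying $\Lambda$ and maximizing over $(x,y)$, we get $\Lambda(N_{-\kappa})^2+\kappa\Lambda(|\ell(\cdot)|)^2\leq\Lambda(N_0)^2$. Since $\Lambda(N_{-\kappa})\leq\Lambda(N_0)\leq1$, part (2) yields
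$$\kappa\,\Lambda(|\ell(\cdot)|)^2\leq2\left(1-(1-\kappa)^{1/(2\tau)}\right).$$
Divide by $\kappa$ and let $\kappa\to0$.
\end{proof}

\section{Bounds on $\bar h^{p,0}$}

We can now prove the main result, from which the theorems of the introduction will follow.

\begin{thm}\label{main}
Let $2\leq n\leq d$ and $\delta\geq1$ be integers. Let $E\subseteq V$ be a split subspace all of whose subspaces of codimension less than $\delta$ have rank at least $n$. Then for $1\leq p\leq n$
$$\dim\psi_p\Big(\bigwedge^pE\Big)\geq\frac{\delta^{\gamma(n,p)}}{(3n)^p},\qquad\text{where}\quad\gamma(n,p)=1+\frac{(p-1)(n-2)}{2(n-1)}.$$
\end{thm}
\begin{proof}
We keep $Z$, $L$, $\tau$, $H$ and $\Lambda$ from Section \ref{metric}.

\medskip
{\em Step 1: concentrating the volume.} For $R>0$ let $g_R$ be the function of Lemma \ref{ext} with all $\lambda_k=1$. Explicitly, $g_R(u)=|u|^2/(2R)$ if $|u|\leq R$, and $g_R(u)=|u|-R/2$ otherwise. Put
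$$\omega_R=\omega(\theta_H,g_R),\qquad Z_R=\{x\in Z:|L(x)|<R\}.$$
By Lemma \ref{int}, both $\vol(H)$ and $\Lambda$ can be computed with $\omega_R$ in place of $\omega_H$.

The function $g_R\circ L$ has locally Lipschitz first derivatives, so the measure $\omega_R^n$ is absolutely continuous. Hence it gives no mass to the proper real analytic subset $\{|L|=R\}$. On $\{|L|>R\}$ it coincides with the finite measure $\omega_H^n$, which does not depend on $R$. Therefore
\begin{equation}\label{tail}
\eta_R:=\frac1{\vol(H)}\int_{Z\setminus Z_R}\omega_R^n\longrightarrow0\qquad\text{as }R\to\infty.
\end{equation}
We take $R$ large, and let $\mu$ be the probability measure on $Z_R$ proportional to $\omega_R^n$.

\medskip
{\em Step 2: the states.} Let $\alpha_j$ and $\ell_k$ be orthonormal bases for $H$. List the forms $\alpha_j$ and $R^{-1/2}\partial\ell_k$ as $e_1,\ldots,e_s$, and let $e:\mC^s\to E$ be the isomorphism $e(z)=\sum z_je_j$. Writing $[z]=i\,e(z)\wedge\overline{e(z)}$, we have on $Z_R$
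$$\omega_R=\sum_j ie_j\wedge\bar e_j.$$
For $\mu$-almost every $x$ the evaluation map $\mC^s\to T_x^*Z$ is surjective. Let $P_x$ be the orthogonal projector, of rank $n$, onto the orthogonal complement of its kernel. Computing in an orthonormal basis of $\im P_x$, we find at $x$
\begin{equation}\label{pointwise}
\langle P_xz,z\rangle\,\omega_R^n=n\,[z]\wedge\omega_R^{n-1},\qquad
\det\left(\langle P_xz_j,z_k\rangle\right)_{j,k\leq n}\,\omega_R^n=\left([z_1]+\cdots+[z_n]\right)^n.
\end{equation}
For $1\leq p\leq n$ define a state on $\bigwedge^p\mC^s$ by
$$\rho_p=\binom np^{-1}\int\textstyle\bigwedge^pP_x\;d\mu(x).$$
An element of $\bigwedge^p\mC^s$ whose associated $p$-form is zero is killed by every $\bigwedge^pP_x$. Hence
\begin{equation}\label{rank}
\rk\rho_p\leq\dim\psi_p\Big(\bigwedge^pE\Big).
\end{equation}

Any $z\in\mC^s$ can be written as $z=z'+z''+iz'''$, where $z'$ involves only the coordinates of the $\alpha_j$, while $z''$ and $z'''$ are real and involve only those of the $\ell_k$. Then $|z|^2=|z'|^2+|z''|^2+|z'''|^2$ and $[z]\leq3\left([z']+[z'']+[z''']\right)$. Thus, for a unit vector $z$,
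\begin{equation}\label{three}
[z]\leq3\left(t_1\,i\alpha\wedge\bar\alpha+\frac{t_2}R\,i\partial\ell\wedge\bar\partial\ell+\frac{t_3}R\,i\partial\ell'\wedge\bar\partial\ell'\right),
\end{equation}
where $\alpha\in E_0$ and $\ell,\ell'\in T$ are unit vectors, $t_j\geq0$ and $t_1+t_2+t_3=1$. Terms with $t_j=0$ are omitted.

\medskip
{\em Step 3: degree one.} We claim that
\begin{equation}\label{one}
\limsup_{R\to\infty}\|\rho_1\|\leq\frac3\tau.
\end{equation}
Let $\ell\in T$ be a unit vector and let $0<\kappa<1$. Apply Lemma \ref{ext} in orthonormal coordinates with $u_1=\ell(u)$, taking $\lambda=(\sqrt{1+\kappa},1,\ldots,1)$. The resulting function $g$ is $N_\kappa+O(1)$, and on $Z_R$
$$\ddb(g\circ L)=\ddb(g_R\circ L)+\frac{\sqrt{1+\kappa}-1}R\;i\partial\ell\wedge\bar\partial\ell.$$
Multiply by $\omega_R^{n-1}/\vol(H)$ and integrate over $Z_R$. The left-hand side gives at most $\Lambda(N_\kappa)$. The first term on the right gives at least $\Lambda(N_0)-\eta_R$, because $\ddb(g_R\circ L)\leq\omega_R$ on $Z$. By Proposition \ref{small}(2),
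$$\frac1{\vol(H)}\int_{Z_R}\frac1R\,i\partial\ell\wedge\bar\partial\ell\wedge\omega_R^{n-1}\leq\frac{1-(1-\kappa)^{1/(2\tau)}+\eta_R}{\sqrt{1+\kappa}-1}.$$
This bound does not depend on $\ell$, and it tends to $1/\tau$ when first $R\to\infty$ and then $\kappa\to0$. The corresponding integral of $i\alpha\wedge\bar\alpha$ is at most $1/\tau$ by Proposition \ref{small}(1). By (\ref{pointwise}),
$$\langle\rho_1z,z\rangle=\frac1{(1-\eta_R)\vol(H)}\int_{Z_R}[z]\wedge\omega_R^{n-1},$$
so (\ref{one}) follows from (\ref{three}).

\medskip
{\em Step 4: degree $n$.} We claim that
\begin{equation}\label{top}
\tr\rho_n^2\leq\frac1{1-\eta_R}\left(\frac{3n}{\sqrt\tau}\right)^n.
\end{equation}
By Lemma \ref{ext} with $\lambda=(1,0,\ldots,0)$, the form $\frac1R\,i\partial\ell\wedge\bar\partial\ell$ agrees on $Z_R$ with an admissible current $\omega(0,g)$ such that $g=|\ell(\cdot)|+O(1)$. By Proposition \ref{small}, both $\Lambda(g)$ and $\Lambda(i\alpha\wedge\bar\alpha)$ are at most $1/\sqrt\tau$. If $z_1,\ldots,z_n$ are orthonormal, (\ref{three}) therefore gives an admissible current $\omega'$, smooth on $Z_R$, with
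$$[z_1]+\cdots+[z_n]\leq\omega'\ \text{ on }Z_R,\qquad\Lambda(\omega')\leq\frac{3n}{\sqrt\tau}.$$
For $\xi=z_1\wedge\cdots\wedge z_n$ we deduce from (\ref{pointwise}) and (\ref{KT}) that
$$\langle\rho_n\xi,\xi\rangle\leq\frac{(\omega'^{\,n})}{(1-\eta_R)\vol(H)}\leq\frac1{1-\eta_R}\left(\frac{3n}{\sqrt\tau}\right)^n.$$
The operator $\bigwedge^nP_x$ is the projector onto a decomposable unit vector $\xi_x$. Hence $\tr\rho_n^2=\int\langle\rho_n\xi_x,\xi_x\rangle\,d\mu(x)$, and (\ref{top}) follows.

\medskip
{\em Step 5: the intermediate degrees.} Identify $\bigwedge^p\mC^s$ isometrically with the antisymmetric tensors, and extend $\rho_p$ by zero to a state on $(\mC^s)^{\otimes p}$. The trace of $\binom np^{-1}\bigwedge^pP_x$ over any one tensor factor is a state supported on $\bigwedge^{p-1}(\im P_x)$. It commutes with the unitary group of $\im P_x$, so by Schur's lemma it equals $\binom n{p-1}^{-1}\bigwedge^{p-1}P_x$. Integrating, we see that the trace of $\rho_p$ over any factor is $\rho_{p-1}$.

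For $2\leq p\leq n-1$, Theorem \ref{SSA} applied to $\rho_{p+1}$, with $A=C=\mC^s$ and $B=(\mC^s)^{\otimes(p-1)}$, gives
$$S(\rho_{p+1})+S(\rho_{p-1})\leq2S(\rho_p).$$
Thus $S(\rho_p)$ is concave in $p$. Together with (\ref{jensen}) and (\ref{rank}), this yields for $1\leq p\leq n$
$$\log\dim\psi_p\Big(\bigwedge^pE\Big)\geq S(\rho_p)\geq\frac{n-p}{n-1}\log\frac1{\|\rho_1\|}+\frac{p-1}{n-1}\log\frac1{\tr\rho_n^2}.$$
Insert (\ref{one}) and (\ref{top}), let $R\to\infty$, and then let $\tau\to\delta$. We obtain
$$\dim\psi_p\Big(\bigwedge^pE\Big)\geq\left(\frac\delta3\right)^{\frac{n-p}{n-1}}\left(\frac{\sqrt\delta}{3n}\right)^{\frac{n(p-1)}{n-1}}=3^{-p}\,n^{-\frac{n(p-1)}{n-1}}\,\delta^{\gamma(n,p)}.$$
Since $n(p-1)\leq p(n-1)$, the theorem is proved.
\end{proof}

Lemma \ref{CdF} translates the hypothesis into one about fibrations.

\begin{cor}\label{excess}
Let $2\leq n\leq d$, and suppose that $\bq\geq e_n(U)+n$. Then for $1\leq p\leq n$
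$$r_p(U)\geq\frac1{(3n)^p}\left(\bq-e_n(U)-n+1\right)^{\gamma(n,p)}.$$
\end{cor}
\begin{proof}
By Lemma \ref{CdF} for the quasi-Albanese morphism, a subspace of $V$ of rank less than $n$ has dimension at most $e_n(U)+n-1$. So Theorem \ref{main} applies to $E=V$ with $\delta=\bq-e_n(U)-n+1$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{A} and \ref{B}]
Having no higher irrational pencils means that $e_d(U)=0$, so Theorem \ref{A} is the case $n=d$ of Corollary \ref{excess}.

In Theorem \ref{B} we may assume $d\geq3$, since otherwise the quasi-Albanese morphism has the required properties. Corollary \ref{excess} with $n=3$ and $p=2$ gives
$$\bq-e_3(U)-2\leq\left(81\,r_2(U)\right)^{4/5}\leq34\,r_2(U)^{4/5},$$
and this is trivially true if the left-hand side is not positive. The cup product $\bigwedge^2H^1(U,\mC)\to H^2(U,\mC)$ factors through $H^2(\pi_1(U),\mC)$, so $r_2(U)\leq b_2(\pi_1(U))$. A generating morphism $U\to G$ of dimension at most two and excess $e_3(U)$ has $\dim G\geq e_3(U)$, and is the one we want.
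\end{proof}

When all the forms are logarithmic derivatives, the result is a statement about function fields. It limits the number of relations among Milnor symbols.

\begin{cor}
Let $F$ be a finitely generated extension of $\mC$, and let $f_1,\ldots,f_s\in F^*$ be multiplicatively independent modulo constants. Let $3\leq n\leq s$, and suppose that any $n$ multiplicatively independent Laurent monomials in the $f_j$ are algebraically independent over $\mC$. Then the symbols $\{f_j,f_k\}$ generate a subgroup of $K_2(F)$ of rank at least
$$\frac1{9n^2}\,(s-n+1)^{\frac32-\frac1{2(n-1)}}.$$
\end{cor}
\begin{proof}
Take a smooth model $U$ of $F$ on which the $f_j$ are units. The morphism $a=(f_1,\ldots,f_s):U\to(\mC^*)^s$ is generating, and $V_a$ is split because $d\log f_j=\partial\log|f_j|^2$. By hypothesis, no quotient of $a$ of dimension less than $n$ has positive excess. By Lemma \ref{CdF}, Theorem \ref{main} applies to $E=V_a$ with $\delta=s-n+1$. The homomorphism $\{f,g\}\mapsto d\log f\wedge d\log g$ sends the subgroup in question to a spanning set of $\psi_2(\bigwedge^2E)$.
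\end{proof}

\begin{rmk}
For fixed $d\geq3$ and large irregularity, Theorem \ref{A} is stronger than (\ref{GA}), and it does not require compactness. Because of the constant, (\ref{GA}) remains better for projective varieties of small irregularity.

In the other direction, $r_p(U)\leq\binom{\bq}{p}$, with equality for the complement of $\bq+1$ general hyperplanes in $\mP^d$. So the best possible exponent in Theorem \ref{A} lies between $\gamma(d,p)$ and $p$. Our loss comes from the square root in Proposition \ref{small}(3), which is the cost of cutting off the forms with residues. We have not determined the best exponent, nor whether an exponent bigger than one is valid for quasi-projective surfaces.
\end{rmk}

\end{document}
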